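# Mott's formula with the exact constant for the Anderson model in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The low-frequency conductivity of the Anderson model on $\mathbb Z^d$ is studied at a Fermi energy in the localized region. The averaged conductivity, divided by $\nu^2\log^{d+1}(1/\nu)$, is shown to converge as the frequency $\nu$ tends to zero, for every $d$. The limit is expressed in terms of the density of states and the decay rate of the Green function. The method treats the potential at selected sites as a set of free variables, and uses expansions with exact remainder terms.

## 1. Introduction

The Anderson model is the operator

$$(H\psi)(x)=-\sum_{y\sim x}\psi(y)+V_x\psi(x)\tag{1.1}$$

on $\ell^2(\mathbb Z^d)$, where the $V_x$ are independent with a common density $\rho$. We assume that $\rho$ is bounded, compactly supported, and continuous almost everywhere. Let $G(x,y;z)$ be the kernel of $(H-z)^{-1}$. As in [1], an energy $E$ is in the *localized region* if, for some $0<s_0<1$ and $C,c>0$,

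$$\mathbb E|G(x,y;z)|^{s_0}\le Ce^{-c|x-y|}\tag{1.2}$$

for all nonreal $z$ with $\mathrm{Re}\,z$ near $E$. In an open interval around $E$ the spectrum is then pure point and simple [2–4]. The real normalized eigenfunctions $\psi_a$ with eigenvalues $E_a$ in this interval satisfy [3]

$$\mathbb E\,Q(x,y)\le Ce^{-c|x-y|},\qquad Q(x,y)\equiv\sum_a|\psi_a(x)\psi_a(y)|\le1.\tag{1.3}$$

We study the zero-temperature conductivity averaged over the frequencies in $[0,\nu]$, as defined by Klein, Lenoble and Müller [1]. In the eigenbasis it is

$$\bar\sigma(\nu)=\frac\pi\nu\,\mathbb E\sum_{E_a\le E<E_b\le E_a+\nu}\psi_b(0)^2(E_b-E_a)X_{ab}^2,\qquad X_{ab}=\sum_xx_1\psi_a(x)\psi_b(x).\tag{1.4}$$

We shall see that the density of states $n(E)$ is continuous in the localized region. We shall also see that there is a norm $\gamma$ on $\mathbb R^d$ such that $-\log|G(0,y;E+i0)|=\gamma(y)+o(|y|)$ in probability.

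**Theorem.** *Let $d\ge1$, and let $E$ be an energy in the localized region with $n(E)>0$. Then*

$$\lim_{\nu\downarrow0}\frac{\bar\sigma(\nu)}{\nu^2\log^{d+1}(1/\nu)}=\frac{\pi(d+2)}{12}\,n(E)^2\int_{\gamma(x)\le1}x_1^2\,dx.\tag{1.5}$$

The law $\nu^2\log^{d+1}(1/\nu)$ was predicted by Mott [5], who attributed it to tunnelling between pairs of localized states. Berezinskii [6] derived it diagrammatically for weak disorder in one dimension, and Mott's argument was refined heuristically in [7, 8]. Klein, Lenoble and Müller [1] proved the upper bound $C\nu^2\log^{d+2}(1/\nu)$ and left open whether the exponent is $d+1$ or $d+2$. We know of no better published bound.

Our method resembles Miyazawa's analysis of reflection coefficients [9]. There a free jump of the potential is placed at an endpoint. The solution of the Riccati equation is fractional linear in this extra variable, which turns the nonlinear problem into a linear one and gives expansions with explicit remainders. The lattice Green function obeys a Riccati equation in each $V_x$, in any dimension, so such variables can be introduced at arbitrary sites.

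Two free variables reduce (1.5) to counting the sites $y$ at which $-\log|G(0,y)|$ lies in a bounded window. For $d\ge2$ this is a renewal problem for a random metric. The main difficulty is to exclude oscillations of the count as the window moves. We do so with a sparse family of further free variables.

Several tools are borrowed. Appendix A follows Talagrand's concentration argument [10] and is modelled on Alexander's estimates [11] in first-passage percolation. Appendix B uses Kneser's lemma on parallel sets [12]; a related count is bounded at most times in [13]. Appendix C uses local modifications in the spirit of [14] and rare resonances as in [15]. Its gain of entropy is related to an argument of Junk [16] for directed polymers.

Sections 2 and 3 set up the formalism. The reduction is made in section 4, and the counting problem is solved in sections 5 and 6.

## 2. Generalized Green function

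We write $|x|$ for the maximum norm and $\Lambda(x,r)$ for the cube $\{|\cdot-x|\le r\}$. The $\sigma$-field generated by the potential *outside* $S$ is $\mathcal F_S$. An event holds *with high probability in $m$* (w.h.p.) if it fails with probability $O(m^{-q})$ for every $q$. In error terms, $q$ is always arbitrarily large.

Let $G_\Lambda$ be the Green function of $H$ restricted to $\Lambda$, extended by zero. For $0<s<1$ we have the a priori bound [2, 3]

$$\mathbb E\big[|G_\Lambda(x,y;z)|^s\,\big|\,\mathcal F_{\{x,y\}}\big]\le C_s.\tag{2.1}$$

For finite $S$, the Schur complement formula gives

$$G|_S=(\xi-\Gamma_S)^{-1},\qquad\Gamma_S(x,y)=z\delta_{xy}+1_{x\sim y}+\sum_{x'\sim x,\ y'\sim y}G_{S^c}(x',y'),\tag{2.2}$$

with $\xi=\mathrm{diag}(V_x)_{x\in S}$. Since $\Gamma_S$ is $\mathcal F_S$-measurable, we may regard $\xi$ as a free variable. All modifications of the potential are understood in this sense.

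Put $\alpha_w=\Gamma_{\{w\}}$ and $u_w=G(\cdot,w)/G(w,w)$. Neither depends on $V_w$. The Riccati equation and its solution are

$$\frac{\partial G(x,y)}{\partial V_w}=-G(x,w)G(w,y),\qquad G(x,y)=G_{\{w\}^c}(x,y)+\frac{u_w(x)u_w(y)}{V_w-\alpha_w}.\tag{2.3}$$

If $V$ is changed by a finitely supported $U$, the new Green function is

$$G'=G-G(U-UG'U)G.\tag{2.4}$$

When $U$ is supported at $w$, the middle factor is $\sigma=U_w/(1+U_wG(w,w))$. Finally, let $\Lambda$ be finite, with $y\in\Lambda$ and $x\notin\Lambda$. Green's formula reads

$$G(x,y)=\sum_{w\in\Lambda,\ w'\notin\Lambda,\ w\sim w'}\big[G(x,w')G(w,y)-G(x,w)G(w',y)\big].\tag{2.5}$$

By (2.1), (2.3) and Hölder's inequality, (1.2) survives the removal of finitely many sites, with constants depending on their number. The resolvent identity then gives $\mathbb E|G_{S^c}(x,y;z)-G_{S^c}(x,y;z')|^c\le C|z-z'|^c$. Hence these functions converge in probability as $z\to E$. The limits are real, as one sees by taking $z'=\bar z$. From now on $z=E$, and the above formulas remain valid.

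Let $\Lambda=\Lambda(x_0,r)\subset\Lambda'$, $x\in\Lambda(x_0,r/2)$ and $y\in\Lambda$. The difference $G_{\Lambda'}(x,y)-G_\Lambda(x,y)$ equals both $\sum G_{\Lambda'}(x,w')G_\Lambda(w,y)$ and $\sum G_\Lambda(x,w)G_{\Lambda'}(w',y)$, summed as in (2.5). The first expression, with $\Lambda'=\mathbb Z^d$, shows that $G_\Lambda(x,y)$ obeys a bound like (1.2). The second then gives

$$\mathbb E\big[|G_{\Lambda'}(x,y)-G_\Lambda(x,y)|^c\,\big|\,\mathcal F_{\Lambda(x_0,r+1)}\big]\le Ce^{-cr}.\tag{2.6}$$

## 3. Basic estimates

The quantity $T(x,y)\equiv-\log|G(x,y)|$ behaves like a random metric:

$$\mathbb P\big(T(x,y)>T(x,w)+T(w,y)+t\,\big|\,\mathcal F_{\{w\}}\big)\le Ce^{-t},\tag{3.1}$$

$$\mathbb P\big(T(x,y)>t\,\big|\,\mathcal F_{\Lambda(x,2)}\big)\le Ce^{-ct}\qquad(y=x\text{ or }y\sim x),\tag{3.2}$$

$$\mathbb P\big(T(x,y)<c|x-y|-t\big)\le Ce^{-ct-c|x-y|}.\tag{3.3}$$

Indeed, by (2.3), $G(x,w)G(w,y)/G(x,y)$ is a sum of at most two terms $\pm1/(V_w-\mathrm{const})$. This gives (3.1).

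For (3.2) with $y\sim x$, apply (2.2) to the set consisting of $x$ and its neighbours. The cofactor that gives $G(x,y)$ is affine in each of the other $V_w$, with top coefficient $\pm1$. Successive integration bounds the moment of order $-1/2$ of its modulus. The determinant has a bounded fractional moment by (2.1). The case $y=x$ follows from (2.1), and (3.3) follows from (1.2). Applying (2.3) along a path, we also see that $G(x,y)\ne0$ almost surely.

To *resample* $S$ means to replace $V|_S$ by an independent copy. Let $F\neq0$ be fractional linear in each $V_w$, $w\in S$, and let $F'$ be its value after resampling. For independent $V_w,V'_w$, the expectation of $|(V_w-a)/(V'_w-a)|^{1/2}$ is bounded uniformly in $a$. Changing one site at a time and using convexity, we obtain

$$\mathbb E\Big[\exp\frac{\big|\log|F/F'|\big|}{4|S|}\,\Big|\,\mathcal F_S\Big]\le C.\tag{3.4}$$

The same bound holds for the deviation of $\log|F|$ from its conditional mean. Suppose that $Y\ge0$, $\mathbb E[Y^2|\mathcal F_S]\le\epsilon^2$ and $R\ge8|S|$. Comparing $T=T(0,y)$ with its conditional mean on both sides gives

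$$\mathbb E\big[Ye^{-|T-u|/R}\big]\le C\epsilon\,\mathbb E\,e^{-|T-u|/R}\qquad(u\in\mathbb R).\tag{3.5}$$

It is proved in appendix A that there is a norm $\gamma$ such that, w.h.p. in $m$,

$$|T(0,y)-\gamma(y)|\le Cm^{5/6}\qquad(|y|\le m).\tag{3.6}$$

By (2.6), this also holds for the Green function of $\Lambda(0,m^2)$, and conditionally on $\mathcal F_{\Lambda(0,m^2)}$. We put $K=\{\gamma\le1\}$ and $B(x,r)=\{w\in\mathbb Z^d:\gamma(w-x)\le r\}$.

Since $G(0,w)\ne0$, $\alpha_0$ is a nonconstant fractional linear function of $V_w$ for $w\neq0$. Its law is therefore absolutely continuous. Now $\pi^{-1}\mathbb E\,\mathrm{Im}\,G(0,0;z)$ is the expected Poisson integral of $\rho$ at $\alpha_0(z)$. Letting $z\to E$ in the upper half plane, we find that the density of states is continuous and that

$$n(E)=\mathbb E\,\rho(\alpha_0).\tag{3.7}$$

As $n(E)>0$, we can fix an open interval $I$ and a number $0<a_0\le1/(4\|\rho\|_\infty)$ such that $\mathbb P(\alpha_0\in I)>0$ and $\rho\ge c$ within distance $a_0$ of $I$.

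## 4. Low-frequency expansion

Put $L=\log(2/\nu)$ and $\zeta_x=\frac12\log\sum_wG(x,w)^2$. Let $\phi(t)=e^{-2t}\sqrt{1-e^{-2t}}$ for $t>0$, and $\phi(t)=0$ otherwise, so that $\int\phi=1/3$. Fix a large $C_0$. For a bounded Lipschitz function $g\ge0$ define

$$\mathcal S(L)=\sum_{|y|\le C_0L}y_1^2\,\mathbb E\big[g(\alpha_0)g(\alpha_y)\,\phi(T(0,y)+\zeta_0+\zeta_y-L)\big].\tag{4.1}$$

In this section we show that

$$\bar\sigma(\nu)/\nu^2\le(\pi/4+o(1))\,\mathcal S(L)+o(L^{d+1})\qquad\text{if }g\ge\rho,\tag{4.2}$$

and that the reverse inequality holds if $g\le\rho$.

**(i) Choice of two sites.** Let $D_{ab}(x,y)=\psi_a(x)\psi_b(y)-\psi_a(y)\psi_b(x)$. Since $\sum_{x,y}D_{ab}^2=2$, translation invariance gives

$$\bar\sigma(\nu)=\frac\pi{2\nu}\sum_{y\ne0}\mathbb EZ_y,\qquad Z_y=\sum(E_b-E_a)X_{ab}^2D_{ab}(0,y)^2,\tag{4.3}$$

where the pairs are those of (1.4). We have $Z_y\le4\nu(\sum_x|x|Q(0,x)Q(x,y))^2$, and so $\mathbb EZ_y^2\le Ce^{-c|y|}$. We may therefore assume $|y|\le L^2/2$, and discard events of probability $e^{-cL^2}$.

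Call $\psi_a$ *near* if $\sum_{|x|\le2L^2}|\psi_a(x)|\ge1/2$, and *far* otherwise. Since $\|\psi_a\|_1\ge1$, (1.3) shows that outside such an event

$$\sum_{\rm near}|\psi_a(x)|\le e^{-c|x|}\quad(|x|\ge4L^2),\qquad\sum_{\rm far}|\psi_a(x)|\le e^{-cL^2}\quad(|x|\le L^2).$$

Pairs with a far member are then negligible, because $\sum_{a,b}X_{ab}^2\psi_b(w)^2\le\sum_x|x|^2Q(w,x)^2$. For near pairs, $|X_{ab}|\le5L^2$.

Let $S=\{0,y\}$. Minami's lemma [17] states that $\mathbb E[\det\mathrm{Im}\,G(z)|_S\,|\,\mathcal F_S]\le\pi^2\|\rho\|_\infty^2$ for $\mathrm{Im}\,z>0$. With $z=E+i\nu$ it gives

$$\mathbb E\Big[\sum D_{ab}(0,y)^2\,\Big|\,\mathcal F_S\Big]\le C\nu^2.\tag{4.4}$$

We may thus also discard $\mathcal F_S$-measurable events of probability $O(L^{-q})$. In particular we assume $|G_{S^c}(x,x')|\le e^{\eta-c|x-x'|}$ for $|x|\le5L^2$, where $\eta=\log^2L$.

**(ii) The remainder term.** For $w\in S$ let $\varphi_w=\delta_w+\sum_{w'\sim w}G_{S^c}(\cdot,w')$. Then $(H-E)\varphi_w$ is supported in $S$, where it is a column of $\xi-\Gamma_S$. Every eigenfunction satisfies the exact relation

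$$\psi_a=\psi_a(0)\varphi_0+\psi_a(y)\varphi_y+(E_a-E)G_{S^c}\psi_a.\tag{4.5}$$

Let $\mathcal N$ be the set of near eigenfunctions with $|E_a-E|\le\nu^{1/2}$. For these, the last term has norm at most $\nu^{1/3}$, even after multiplication by $1+|x|$. This follows from its explicit form for $|x|\le4L^2$, and from the decay of the other terms elsewhere.

If $|y|\le\sqrt L$, we conclude that $|X_{ab}|\le C\sqrt L$. By (4.4), these $y$ contribute $O(L^{1+d/2})$ to $\bar\sigma/\nu^2$.

**(iii) The two-level matrix.** Let $|y|>\sqrt L$. We write $\epsilon$ for quantities of the form $e^{-c\sqrt L}$. Put $A_w=\|\varphi_w\|^2$, so that $1\le A_w\le Ce^{2\eta}$, and put $e_w=\varphi_w/\sqrt{A_w}$. The off-diagonal elements of $1$ and $x_1$ between $e_0$ and $e_y$ are $O(\epsilon)$. The diagonal elements of $x_1$ differ by $\ell_y=y_1+O(\eta)$. The matrix $h$ of $H-E$ has entries

$$h_{ww}=\frac{V_w-\Gamma_S(w,w)}{A_w},\qquad|h_{0y}|=\tau\equiv\frac{|\Gamma_S(0,y)|}{\sqrt{A_0A_y}}.$$

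For $\psi_a\in\mathcal N$ put $v_a=(\sqrt{A_w}\psi_a(w))_{w\in S}$. By (4.5), these vectors are orthonormal up to $O(\epsilon)$, so $|\mathcal N|\le2$. Pairing the eigenvalue equation with $e_w$ gives

$$hv_a=(E_a-E)(v_a+O(\epsilon)).\tag{4.6}$$

Hence a pair can contribute only if $\|h\|\le2\nu$. Conversely, if $\|h\|\le2\nu$, then $\|(H-E)e_w\|\le C\nu e^\eta$. The far components of $e_w$ are negligible, so both $e_w$ lie within $O(\epsilon)$ of the span of $\mathcal N$. Thus $|\mathcal N|=2$.

In this case, write the eigenvalues of $h$ as $m\pm\omega/2$, where $\omega^2=\Delta^2+4\tau^2$ and $\Delta=h_{00}-h_{yy}$. By (4.6) they equal $E_b-E$ and $E_a-E$ up to $O(\epsilon\nu)$. With $k=|v_b(0)v_b(y)|$, we have $|X_{ab}|=|\ell_y|k+O(\epsilon)$ and $\tau=\omega k+O(\epsilon\nu)$. Therefore

$$(E_b-E_a)X_{ab}^2D_{ab}(0,y)^2=\frac{\ell_y^2\tau^2/\omega+O(\epsilon\nu)}{A_0A_y}.$$

The pair is counted exactly when $|m|\le\omega/2$ and $\omega\le\nu$, except on a set of area $O(\sqrt\epsilon\,\nu^2)$ in the $(m,\Delta)$ plane.

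**(iv) Integration over the free variables.** We have $dV_0\,dV_y=A_0A_y\,dm\,d\Delta$, and $g(V_w)=g(\Gamma_S(w,w))+O(\epsilon)$ on the domain. Moreover,

$$\iint_{|m|\le\omega/2,\ \omega\le\nu}\frac{\tau^2}\omega\,dm\,d\Delta=2\tau^2\sqrt{(\nu^2-4\tau^2)_+}=\frac{\nu^3}2\phi(-\log\tau-L).$$

The terms with $|y|>C_0L$ are negligible, since $\mathbb E\tau^c\le Ce^{-c|y|}$.

The resulting expression does not involve $V_0$ and $V_y$, so we give them their original law again. Then w.h.p. $|V_w-\Gamma_S(w,w)|\ge e^{-\eta}$. From (2.2) and $G(\cdot,w)=G(0,w)\varphi_0+G(y,w)\varphi_y$ we obtain

$$\alpha_w=\Gamma_S(w,w)+O(\epsilon),\qquad-\log\tau=T(0,y)+\zeta_0+\zeta_y+O(\epsilon).$$

Finally $\ell_y^2=y_1^2+o(|y|^2)$, and by lattice symmetry this error contributes $o(1)\mathcal S(L)$. This proves (4.2) and its reverse.

## 5. Distribution of $T(0,y)$

We write $T=T(0,y)$, and sums over $y$ are over $|y|\le C_0L$. Put $\beta=(d+2)\int_Kx_1^2\,dx$. It is proved in appendix B that

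$$\sum_y\mathbb P(|T-u|\le1)\le CL^{d-1}\qquad(u\in\mathbb R),\tag{5.1}$$

$$\lim_{k\to\infty}\limsup_{L\to\infty}\sup_{|u-L|\le k}\Big|\frac1{kL^{d+1}}\sum_yy_1^2\,\mathbb P(u-k<T\le u)-\beta\Big|=0.\tag{5.2}$$

We first make the weights in (4.1) local. Define $\alpha_x^{(j)}$ and $\zeta_x^{(j)}$ from $G_{\Lambda(x,j)}$, and let $\mathcal S^{(j)}$ be the corresponding sum, with $T$ unchanged. By section 2, $\mathbb E\exp(c|\zeta_x^{(j)}|)\le C$. Also, both local quantities are within $Ce^{-cj}$ of their limits, except with probability $Ce^{-cj}$. We have

$$|\phi(t)-\phi(t')|\le C\min(1,|t-t'|)^{1/4}\big(e^{-|t|}+e^{-|t'|}\big).$$

So the integrands for $j$ and $j+1$ differ by at most $Ye^{-|T-L|/R}$, with $R=Cj^d$. Here $Y$ depends only on the two cubes, and $\mathbb EY^2\le Ce^{-cj}$. Using (3.5) and (5.1), and summing over $j$, we get

$$|\mathcal S(L)-\mathcal S^{(j)}(L)|\le Ce^{-cj}L^{d+1}.\tag{5.3}$$

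Fix $j$, put $\zeta=\zeta_0^{(j)}+\zeta_y^{(j)}$, and define a measure on $\mathbb R$ by

$$\mu_L(f)=L^{-d-1}\sum_yy_1^2\,\mathbb E\big[g(\alpha_0^{(j)})g(\alpha_y^{(j)})f(T+\zeta-L)\big].$$

By (3.5) and (5.1), unit intervals have uniformly bounded mass. Let $\mu$ be any vague limit point as $L\to\infty$.

Let $T'$ be obtained by resampling the two cubes. It has the law of $T$ and is independent of the weights. The indicator of an interval takes the same value at $T+\zeta$ and $T'$, unless $T$ is within $|\zeta|+|T-T'|$ of an endpoint. By (3.4), (3.5) and (5.1), this exception has bounded mass, whatever the length of the interval. Thus (5.2) gives

$$\lim_{k\to\infty}\frac{\mu([0,k])}k=\lim_{k\to\infty}\frac{\mu([-k,0])}k=\beta_j\equiv\beta\big(\mathbb Eg(\alpha_0^{(j)})\big)^2.\tag{5.4}$$

In the next section we prove the stronger statement

$$\mu(dt)=\beta_j\,dt.\tag{5.5}$$

It implies $L^{-d-1}\mathcal S^{(j)}(L)=\mu_L(\phi)\to\beta_j/3$. Let $j\to\infty$, and then let $g$ tend to $\rho$ almost everywhere, from above and from below. By (3.7), (4.2) and (5.3), the limit in (1.5) exists and equals $\pi\beta n(E)^2/12$.

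## 6. Validity of (5.5)

We first derive an expansion for the law of a polynomial in very heavy-tailed variables. We then find such variables, approximately, inside the Anderson model.

**(i) One variable.** Let $0<p\le1/2$, and let $\delta>0$ be small compared with $p$. Let $\kappa$ have density $\frac\delta2|\kappa|^{-1-\delta}$ on $|\kappa|\ge1$. For bounded $f$ put

$$\mathcal Kf(t)=\int_0^\infty e^{-\delta v}f(t-v)\,dv,\qquad f^*(t)=\sup_u|f(u)|e^{-p|t-u|/4}.$$

For real $a,a'$, $|\kappa^0|\le1$ and $M=\max(1,|a|,|a'|)$, we claim that

$$\Big|M^\delta\,\mathbb E\Big[\frac{|\kappa+a'|^p-|\kappa^0+a'|^p}{|\kappa+a|^p}\,f\Big(t-\log\frac{|\kappa+a|}M\Big)\Big]-\delta\,\mathcal Kf(t)\Big|\le C_*\delta f^*(t),\tag{6.1}$$

where $C_*$ depends only on $p$.

To see this, put $x=\kappa/M$ and $x'=(\kappa+a)/M$. The first term is an integral against $\frac\delta2|x|^{-1-\delta}dx$. For $|x|\ge3$ the fraction is $1+O(|x|^{-p})$. Changing the variable to $x'$ gives $\delta\mathcal Kf(t)$, with an admissible error.

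For $|x|\le3$ the fraction is bounded by $C|x|^p(1+|x/x'|^p)$. Indeed, its numerator divided by $M^p$ is at most $|2x|^p$ in modulus, and is $O(|x|)$ when $M=|a'|$. The integral of this bound against $|x'|^{-p/4}|x|^{-1-\delta}$ is uniformly bounded. This proves (6.1).

Taking $f=1$, we have

$$\mathbb E\,\frac{|\kappa+a'|^p-|\kappa^0+a'|^p}{|\kappa+a|^p}\ge\frac12M^{-\delta}.\tag{6.2}$$

**(ii) Many variables.** Let $P$ be a nonzero real polynomial in independent copies $\kappa_1,\dots,\kappa_N$, affine in each of them. Let $P_i$ be obtained by replacing the first $i$ variables by numbers $\kappa_1^0,\dots,\kappa_i^0\in[-1,1]$. Then

$$1=\sum_{i=1}^N\frac{|P_{i-1}|^p-|P_i|^p}{|P|^p}+\Big|\frac{P_N}P\Big|^p.$$

As functions of $\kappa_i$, write $P=B(\kappa_i+a)$ and $P_{i-1}=B'(\kappa_i+a')$. Terms with $B'=0$ vanish, and otherwise $B\ne0$ almost surely. By (6.2), $\mathbb E|P_i/P|^p$ decreases with $i$, and $\sum_i\mathbb E[|B'/B|^pM^{-\delta}]\le2$.

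Define a finite *positive* measure by $\theta(f)=\delta\sum_i\mathbb E[|B'/B|^pM^{-\delta}f(-\log|BM|)]$. Applying (6.1) to each term gives

$$\big|\mathbb Ef(-\log|P|)-\theta(\mathcal Kf)\big|\le C_*\theta(f^*)+\|f\|_\infty\,\mathbb E|P_N/P|^p.\tag{6.3}$$

**(iii) The free variables.** By (3.6), we may restrict $\mu_L$ to $|y|\ge cL$ without changing $\mu$. Fix such a $y$, and put

$$\epsilon_1=L^{-1/2},\qquad\epsilon_2=L^{-1/2+\delta/8},\qquad b=e^{\sqrt{\log L}},\qquad\Pi_w=\frac{G(0,w)G(w,y)}{G(0,y)}.$$

Let $\mathcal Y$ contain each site of $\mathsf A=\{|y|/4\le|w|\le3|y|/4\}$ independently with probability $\epsilon_1$. Let $\mathcal Z$ consist of the points of $\mathcal Y$ with no other point of $\mathcal Y$ within distance $b$. Define $\hat\alpha_w$ like $\alpha_w$, but from the cube $\Lambda(w,\log^2L)$. Put $\kappa_w=a_0/(V_w-\hat\alpha_w)$.

For $w\in\mathcal Z$ with $\hat\alpha_w\in I$, we use three densities for $V_w$:

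- $\rho_0$ is $\rho$ conditioned on $|\kappa_w|\le1$, so that $\rho_0\le2\rho$.
- $\rho_1$ gives $\kappa_w$ the law of step (i).
- $\rho_2$ is the restriction of $\rho_1$ to $|\kappa_w|>L^{1/4}$. Its mass is $L^{-\delta/4}$.

For $0\le t\le1$, let $\mathbb Q_t$ be the law under which these $V_w$ are conditionally independent with density

$$\rho+t\epsilon_2(\rho_2-L^{-\delta/4}\rho_0),$$

all other sites keeping their law. Thus $\mathbb Q_0=\mathbb P$. For $t=1$ and large $L$, the density dominates $\epsilon_2\rho_1$, since $\rho_1-\rho_2\le CL^{1/4}\rho$. We can therefore realize $\mathbb Q_1$ by declaring each such $w$ *special* with probability $\epsilon_2$, and giving special sites the density $\rho_1$. Define

$$P=G(0,y)\,\frac{\det(\xi-\Gamma_{\mathcal Z})}{\prod_{w\in\mathcal Z}(V_w-\hat\alpha_w)}.$$

By Cramer's rule in (2.2), the numerator $G(0,y)\det(\xi-\Gamma_{\mathcal Z})$ is a cofactor times a factor independent of $V|_{\mathcal Z}$. So $P$ is affine in each $\kappa_w$.

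The proof of (2.6), applied to punctured cubes, shows that w.h.p. $\Gamma_{\mathcal Z}-\mathrm{diag}(\hat\alpha_w)=O(e^{-c\log^2L})$. Also, w.h.p. all $|\kappa_w|\le\exp(\log^{3/2}L)$. Hence, w.h.p. under each law used below,

$$P=G(0,y)(1+O(L^{-q})),\qquad\partial_{V_w}\log|P|=-\Pi_w+O(L^{-q})\quad(w\in\mathcal Z).\tag{6.4}$$

We apply (6.3) to the special variables, with the values $\kappa^0_w$ drawn from $\rho_0$.

**(iv) The remainder term.** We show that the last term of (6.3) has mean $O(L^{-q})$. By (2.6), we can fix $r_0$ such that the event $\mathcal T_w=\{\hat\alpha_w\in I,\ |\kappa_w|\le1\}$ has probability at least $c_0>0$ given $\mathcal F_S$, where $S=\Lambda(w,r_0)$. Take $p=1/(100d|S|)$.

Let each special site start at $\kappa_w^0$, and switch to $\kappa_w$ at an independent uniform time in $[0,1]$. Put $R_t=|P(0)/P(t)|^p$, where $P(t)$ is the value at time $t$. We must bound $\mathbb ER_1$.

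Use (6.2) with $a'=a$. With exponent $2p$ it gives $\mathbb ER_t^2\le1$. With exponent $p$ it shows that a switch at $w$ reduces $R_t$, on average, by a fraction at least

$$\tfrac12\max(1,|a|)^{-\delta}\ge c\min\big(1,\big|\partial_{V_w}\log|P|\big|\big)^\delta.$$

Call $w\in\mathsf A$ *free* if no point of $\mathcal Y$ lies within distance $b$. If $w$ is free and $\mathcal T_w$ holds, we can add $w$ to $\mathcal Y$ as a special site that has not yet switched. This leaves $R_t$ unchanged. For $t\le1/2$, it multiplies the probability density of the configuration by at least $\epsilon_1\epsilon_2/2$. By (6.4),

$$\frac d{dt}\mathbb ER_t\le-c\epsilon_1\epsilon_2\sum_w\mathbb E\big[R_t\min(1,|\Pi_w|)^\delta;\ w\text{ free},\ \mathcal T_w\big]+O(L^{-q}).\tag{6.5}$$

Put $W_w=\min(1,\max_{w'\sim w}|G(0,w)G(w',y)/G(0,y)|)$. For free $w$, condition on everything except $V|_S$, which has its original law. The ratio $P(0)/P(t)$ is fractional linear in each of these variables. Let $Z$ be the conditional mean of $\log(R_tW_w^\delta)$.

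By (3.4), the conditional mean of $R_tW_w^\delta$ is at most $Ce^Z$. By (3.1), (3.2) and (3.4), $R_t\min(1,|\Pi_w|)^\delta\ge ce^Z$, except with conditional probability $c_0/2$. So each expectation in (6.5) is at least $c\,\mathbb E[R_tW_w;\ w\text{ free}]$.

W.h.p. the clusters formed by the $2b$-neighbourhoods of the points of $\mathcal Y$ have diameter at most $b^2$. There are then $L^{1-o(1)}$ disjoint boundaries of free sites that separate $0$ from $y$. On each of them $\sum W_w\ge c$, by (2.5). Thus, for $t\le1/2$,

$$\frac d{dt}\mathbb ER_t\le-L^{\delta/8-o(1)}\,\mathbb ER_t+O(L^{-q}),$$

and $\mathbb ER_1\le\mathbb ER_{1/2}=O(L^{-q})$.

**(v) Return to the original law.** We need to know that few sites can influence $T$. For fixed $A,\epsilon>0$ and large $L$, uniformly in $\mathcal Z$, $t$ and $u$,

$$\sum_{w\in\mathsf A}\mathbb Q_t\big(|\Pi_w|\ge L^{-A},\ |T-u|\le b\big)\le L^{1+\epsilon}\,\mathbb Q_t(|T-u|\le2b)+L^{-2}.\tag{6.6}$$

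This is proved in appendices C and D.

Let $f$ be Lipschitz with compact support. Let $F$ be either $f(T-u)$ or $g(\alpha^{(j)}_0)g(\alpha^{(j)}_y)f(T+\zeta-u)$. The derivative of $\mathbb E_{\mathbb Q_t}F$ is $\epsilon_2L^{-\delta/4}$ times a sum over $w$. Each term is the mean change of $F$ when a sample from $\rho_0$ is replaced by a sample from $L^{\delta/4}\rho_2$.

Except with probability $L^{-d-2}$, both samples stay $L^{-C}$ away from the zero and the pole in (2.3). Then $|\sigma|\le L^C$ in (2.4), and $T$ changes by $O(\log L)$. For large $A$, the change of $F$ is therefore negligible unless the first configuration belongs to the event in (6.6).

The law of the first configuration is at most twice the law $\mathbb Q_t$ belonging to $\mathcal Z\setminus\{w\}$. Removing $w$ from $\mathcal Y$ produces a factor at most $2\epsilon_1$. Averaging over $\mathcal Y$, and using (6.6) with $\epsilon=\delta/16$, we find

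$$\Big|\frac d{dt}\mathbb E_{\mathbb Q_t}F\Big|\le CL^{-\delta/16}\,\mathbb Q_t(|T-u|\le2b)+CL^{-2}.$$

Sum over $y$, and take the supremum over $t$ and $u$. Since $bL^{-\delta/16}\to0$, the first choice of $F$ shows that (5.1) holds for all the averaged laws $\mathbb Q_t$. The second choice then shows that replacing $\mathbb P$ by $\mathbb Q_1$ changes $\mu_L(f)$ by $o(1)$.

**(vi) Conclusion.** Averaging (6.3) with the weights of $\mu_L$, we obtain finite positive measures $\theta_L$ such that

$$|\mu_L(f)-\theta_L(\mathcal Kf)|\le C_*\theta_L(f^*)+o(1),\tag{6.7}$$

uniformly over the translates of $f$.

Take a large fixed $k$, let $\delta\le k^{-2}$, and let $1_{[u-k,u]}\le f\le1_{[u-k-1,u+1]}$. The function $\mathcal Kf-C_*f^*$ is at least $k/2$ on $[u,u+1]$. It is at least $-Ce^{-p|t-u+k|/4}$ everywhere, with $C$ independent of $k$. Hence $\Theta=\sup_u\theta_L([u,u+1])$ satisfies $k\Theta/2\le Ck+C\Theta$. So $\Theta$ is bounded for large $L$, uniformly in $\delta$.

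We have $\theta_L(\mathcal Kf)=\int J_Lf$, where

$$J_L(t)=\int_{t'>t}e^{-\delta(t'-t)}\theta_L(dt'),\qquad J_L'=\delta J_L-\theta_L.$$

Since $e^{-\delta t}J_L(t)$ is nonincreasing, (6.7) shows that $J_L$ is uniformly bounded. Pass to subsequences, first as $L\to\infty$ and then as $\delta\to0$. We obtain a bounded nonincreasing function $J$ and a finite measure $\theta=-J'$ such that

$$\Big|\mu(f)-\int Jf\Big|\le C_*\theta(f^*).$$

By (5.4), $J(+\infty)=J(-\infty)=\beta_j$. Therefore $J$ is constant and $\theta=0$. This proves (5.5), and with it the theorem.

## 7. Examples

**Example 1.** Let $V_x$ be uniform on $[-W,W]$, with $W$ large depending on $d$. Then (1.2) holds at all energies [2], and $n(E)>0$ for $|E|<2d+W$ by [18] and continuity. So (1.5) holds throughout the interior of the spectrum.

**Example 2.** For $d=1$, (1.2) holds at any disorder [3], and $\gamma(1)$ is the Lyapunov exponent. The limit in (1.5) becomes $\pi n(E)^2/(6\gamma(1)^3)$.

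## 8. Summary

With the potential at two sites as free variables, the expansion (4.5) reduces the conductivity to the sum (4.1). Geometric estimates determine the average of this sum over long intervals of $\log\nu$. The expansion (6.3) shows that any limiting profile is governed by a monotone function, and the two facts together give (1.5). Like the bound of [1], the result concerns the averaged conductivity. Pointwise values of a density of the conductivity measure are not considered here.

## Appendix A. Asymptotic behavior of $T(0,y)$

Put $\ell=\lceil\sqrt m\,\rceil$ and $\eta=\log^2m$. By (2.6) and (3.1)–(3.3), the following event $\mathcal G$ holds w.h.p. For all points of $\Lambda(0,m^2)$:

- the triangle inequality holds with error $\eta$;
- $c|x-x'|-\eta\le T(x,x')\le\eta(1+|x-x'|)$;
- if $|x-x'|\le\ell$, then $T(x,x')$ is within 1 of its value for the cube $\Lambda(x,\ell\eta^2)$.

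On $\mathcal G$, start from $x_0=y$. As long as $|x_i|>\ell$, apply (2.5) to $\Lambda(x_i,\ell)$. This gives $x_{i+1}$ at distance $\ell$ with

$$T(0,x_{i+1})+T(x_{i+1},x_i)\le T(0,x_i)+C\eta.$$

Each step lowers $T(0,x_i)$ by at least $c\ell$. After adding $0$ as a last point, we have a chain of $k\le C(T(0,y)+\ell)/\ell$ steps with

$$\sum_iT(x_i,x_{i+1})\le T(0,y)+Ck\eta.\tag{A.1}$$

Divide space into blocks of side $\ell$. Let $w_B$ be the number of cubes $\Lambda(x_i,\ell\eta^2)$ meeting the block $B$. Apart from the last point, $c|i-i'|\ell\le\eta(2+|x_i-x_{i'}|)$. Hence $\sum w_B^2\le\eta^Ck$. For another potential $V'\in\mathcal G$, the same chain gives

$$T'(0,y)\le T(0,y)+Ck\eta+C\eta\ell\sum_Bw_B1(V|_B\ne V'|_B).$$

Talagrand's inequality [10] states the following for a product measure. If each $V\in\mathcal A$ has a unit weight vector for which its weighted Hamming distance to $\mathcal A'$ is at least $t$, then $\mathbb P(\mathcal A)\mathbb P(\mathcal A')\le e^{-t^2/4}$. Apply it to $\mathcal G\cap\{T\le a\}$ and $\mathcal G\cap\{T\ge a+m^{4/5}\}$, with $t=m^{1/20}\eta^{-C}$. Since $\mathbb ET^2\le Cm^2$, we find that w.h.p.

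$$|T(0,y)-\mathbb ET(0,y)|\le Cm^{4/5}.\tag{A.2}$$

For a large constant $C$, the even function $\bar T(y)=\mathbb ET(0,y)+C$ is subadditive and comparable to $1+|y|$. So $\gamma(y)=\lim_k\bar T(ky)/k\le\bar T(y)$ extends to a norm. It is the decreasing limit of the norms

$$\gamma_\ell(y)=\min\Big\{\sum t_i\bar T(y_i):\ y=\sum t_iy_i,\ t_i\ge0,\ |y_i|\le\ell\Big\}.$$

Let $\ell<|y|\le\ell^2$. Choose a potential for which (A.1) holds, and (A.2) holds for $y$ at scale $|y|$ and for all the steps at scale $\ell$. This gives $\gamma_\ell(y)\le(1+C\ell^{-1/5})\bar T(y)$. Hence $\gamma_\ell\le(1+C\ell^{-1/5})\gamma_{\ell^2}$, and by iteration $\gamma_\ell\le(1+C\ell^{-1/5})\gamma$.

The minimum defining $\gamma_\ell$ is attained with at most $d$ terms. Rounding the $t_i$ gives $\bar T(y)\le\gamma_\ell(y)+C\ell$. With $\ell\approx|y|^{5/6}$ we obtain $0\le\bar T(y)-\gamma(y)\le C|y|^{5/6}$ for $y\neq0$. Together with (A.2), this proves (3.6).

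## Appendix B. Proof of (5.1) and (5.2)

Let $w(y)=W(y/L)$, where $\log W$ is Lipschitz and $W(x)\le Ce^{-|x|}$. Put

$$N_k(u)=\frac1k\sum_{y\in\mathbb Z^d}w(y)\,\mathbb P(u-k<T(0,y)\le u),\qquad\bar N_k=\sup_uN_k(u).$$

Let $\Omega$ be the measure on $\partial K$ defined by $dx=r^{d-1}dr\,d\Omega$.

**(i) Comparison with a distance.** Given $m$, put $\eta=m^{6/7}$. Call $y$ *regular* if, for all $x,x'\in B(y,3m)$,

$$|T(x,x')-\gamma(x-x')|\le\eta,\qquad T(0,x)\le T(0,x')+\gamma(x-x')+\eta.$$

By (3.1) and (3.6), this holds w.h.p. conditionally on $\mathcal F_{\Lambda(y,m^2)}$.

Let $u_0>4m$ and $t(y)=T(0,y)-u_0$. Let $D$ be the $\gamma$-distance to the finite set $U=\{t\le0\}$. If $y$ is regular, and $t(y)$ or $D(y)$ lies in $(0,2m]$, then

$$|t(y)-D(y)|\le3\eta.\tag{B.1}$$

Indeed, $t(y)\le D(y)+\eta$ whenever $D(y)\le3m$. Conversely, $t(y)>0$ implies $0\notin B(y,3m)$. Formula (2.5) for $B(y,t(y)+2\eta)$ then produces a point of $U$ on the boundary of that ball.

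For any $y$ with $t(y)$ or $D(y)$ in $(0,2m]$, we have $0<t(y)\le2m+O_y$. Here $O_y$ is the sum of $|T(0,x)-T(0,x')|$ over the edges of $\Lambda(y,Cm)$. By (3.1) and (3.2), $O_y/(Cm^d)$ has a bounded conditional exponential moment. So (3.5), with $R=Cm^{2d}$, bounds the expected weight of the *irregular* such $y$ by

$$Cm^{-q}\sum_yw(y)\,\mathbb Ee^{-|T(0,y)-u_0|/R}\le C\bar N_k\qquad(1\le k\le m).\tag{B.2}$$

**(ii) Upper bound.** Let $k_0\le k\le L^{9/10}$ with $k_0$ large, $m=k^{13/12}$, $u>5m$ and $u_0=u-m$. Order $U$, and assign each point of $\mathbb R^d$ to its first nearest point of $U$. By the triangle inequality, each cell is star-shaped about that point.

Polar coordinates in the cells give $\int_{D\in A}w=\int_A\chi(r)\,dr$ for intervals $A$, where

$$\chi(r)\le(1+Ck/m)\chi(r')\qquad(m-3k\le r'\le r\le m+k).$$

Compare the averages of $\chi$ over $[m-k-4\eta,m+4\eta]$ and $[m-2k+4\eta,m-4\eta]$. Both endpoints of the second interval are the smaller ones. Replacing integrals by lattice sums, and using (B.1) and (B.2), we obtain

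$$N_k(u)\le(1+Ck^{-1/14})N_{2k}(u)+C\bar N_k/k.\tag{B.3}$$

If $u\le5m$, or if $L^{9/10}<k\le2L^{9/10}$, the error in (3.6) is $o(k)$ for all relevant $y$. Distant $y$ are removed by (3.3) or by the decay of $w$. In both cases $N_k(u)\le CL^{d-1}$ directly. In the second case we also have $N_k(u)=(\int W\,d\Omega+o(1))L^{d-1}$ for $u=L+o(L)$.

Consequently $\bar N_k\le\max\{CL^{d-1},(1+Ck^{-1/14})\bar N_{2k}\}$. Iteration gives $\bar N_k\le CL^{d-1}$, which proves (5.1). Iterating (B.3) now gives, for $|u-L|\le k$,

$$\limsup_{L\to\infty}L^{1-d}N_k(u)\le\int W\,d\Omega+Ck^{-1/14}.\tag{B.4}$$

**(iii) Lower bound.** Take $m=k$ and $u_0=u-k$. W.h.p., $U\subset\Lambda(0,C_0L/2)$ and $|U|\ge(1-o(1))|K|L^d$. Apply the Brunn–Minkowski inequality to the union of the unit cubes centred in $U$. It shows that at least $(1-o(1))(k-4\eta)d|K|L^{d-1}$ sites have $0<D\le k-3\eta$. By (B.1) and (B.2),

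$$\liminf_{L\to\infty}\frac1{kL^{d-1}}\sum_{|y|\le C_0L}\mathbb P(u-k<T\le u)\ge d|K|-Ck^{-1/7}.$$

Since $\Omega(\partial K)=d|K|$, this and (B.4) determine the total mass. Now apply (B.4) to weights equal to $1+x_1^2$ and $C-x_1^2$ on $|x|\le C_0$. As $\int x_1^2\,d\Omega=\beta$, we obtain (5.2).

## Appendix C. Probability of lowering $T$

For large $s$ put $m=s^{17/16}$, $r=s^{9/8}$ and $\eta=r^{6/7}$, so that $\eta\ll s\ll m\ll r$. An asterisk refers to the cube $\Lambda(0,r^2)$. Call $x,x'$ *admissible* if $r/2\le\gamma(x),\gamma(x')\le r$. We prove that *for every $\lambda>0$, w.h.p. in $s$, all admissible pairs satisfy*

$$\mathbb P\big(T^*(x,x')\le2r-s\,\big|\,\mathcal F_{\Lambda(0,m)}\big)\ge e^{-\lambda s}.\tag{C.1}$$

**(i) The case $\lambda>1$.** By (2.6) and the independence of disjoint cubes of radius $s^{1/4}$, w.h.p. some $w\in\Lambda(0,\sqrt s)$ has $\alpha_w^*\in I$. By (3.6), it also has $|u_w^*(x)u_w^*(x')|\ge e^{-2r-C\eta}$. So w.h.p. one particular $w$ has both properties with conditional probability at least $s^{-d}$.

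Neither property involves $V_w$. By (2.3), it suffices that $V_w$ lie within $e^{-s-C\eta}$ of $\alpha_w^*$, on the appropriate side. This proves (C.1) for $\lambda>1$.

We now assume (C.1) for some $\lambda\le1+1/(100d)$, and deduce it for $\lambda'=\lambda(1-1/(200d))$. Iteration then proves the claim.

**(ii) A local modification.** We first note a consequence of (2.4). Fix $V$ with $|G(x,x)|\le M$, where $M$ is large, and resample $x$. The density of $\sigma$ is at most $CM^2$, and $\mathbb P(|\sigma|>M)\le C/M$. So for given $v,v'$, with probability $1-O(1/M)$,

$$|\sigma|\le M,\qquad|G'(v,v')|\ge M^{-5}\max\big(|G(v,v')|,\,|G(v,x)G(x,v')|\big).\tag{C.2}$$

Call the origin *good* if the following hold:

- (C.1) holds for all admissible pairs;
- $|T^*(v,v')-\gamma(v-v')|\le\eta$ on $B(0,2r)$;
- given $\mathcal F_{\Lambda(0,m)}$, the probability that $\max|G^*|>e^{Cs}$ is at most $e^{-2s}$.

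This holds w.h.p. for large $C$. Call the origin *screened* if $|G-G^*|\le e^{-cr^2}$ on $B(0,2r)$. Both notions are carried to other sites by translation.

When the first and third conditions hold, choose a subset $\mathcal M_{x,x'}$ of $\{T^*(x,x')\le2r-s,\ \max|G^*|\le e^{Cs}\}$ with conditional probability exactly $\frac12e^{-\lambda s}$. Otherwise let it be empty. Let $\chi_0$ be the average of $\mathbb P(\mathcal M_{x,x'}|\mathcal F_{\{x,x'\}})$ over admissible pairs, and let $\chi_w$ be its translate. Then $\chi_w$ depends only on $\Lambda(w,r^2)$, $0\le\chi_w\le1$, and $\mathbb E\chi_w\le e^{-\lambda s}$.

Let $a,a'\notin B(w,2r)$, and let $\mathcal A$ be an event on which $w$ is good and screened. Let $\mathcal A^+$ consist of the potentials $V''$ that agree outside $B(w,r)$ with some $V\in\mathcal A$, have $|G''|\le e^{Cs}$ on that ball, and satisfy

$$T''(a,a')\le T(a,w)+\min_{w'\sim w}T(w',a')-s+C\eta.$$

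We claim that, conditionally on $\mathcal F_{B(w,r)}$,

$$\mathbb E[\chi_w;\mathcal A^+]\ge e^{-\lambda s-o(s)}\,\mathbb P(\mathcal A).\tag{C.3}$$

To prove this, take $w=0$. For $V\in\mathcal A$, let $x$ and $x'$ maximize $|G(a,\cdot)|$ and $|G(\cdot,a')|$ on $B(0,r)$. By (2.5),

$$|G(a,v)|\le e^{-r+\gamma(v)+3\eta}|G(a,x)|\qquad(v\in B(0,r)),$$

and similarly for $a'$. In particular, $x,x'$ are admissible.

Resample $\Lambda(0,m)$. The result $V'$ lies in $\mathcal M_{x,x'}$ with probability $\frac12e^{-\lambda s}$. On the ball, $G'=(1+GU)^{-1}G$, and $(1+G^*U)^{-1}=1-G^{*\prime}U$ has norm at most $e^{Cs}$. Hence $G'-G^{*\prime}=O(e^{-cr^2})$ there, and $T'(x,x')\le2r-s+1$.

By (2.4) and the preceding display, $G(a,x)$ and $G(x',a')$ change only by factors $1+o(1)$. The entries of $G'$ on $\{x,x'\}$ are at most $e^{3\eta}$. Now resample $x$ and then $x'$. Two applications of (C.2) show that the result lies in $\mathcal A^+$ with probability at least $1/2$.

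For a fixed pair, each resampling preserves $\mathbb P$. So the probability of this sequence of events is at most $\mathbb E[\mathbb P(\mathcal M_{x,x'}|\mathcal F_{\{x,x'\}});\mathcal A^+]$. Summing over the $e^{o(s)}$ pairs gives (C.3).

**(iii) Good boundaries.** Let $s$ be a fixed multiple of $\log N$, with $N$ large, and put $\ell=r^2\log^2N$. A block of side $r^2$ contains a site that is not good with probability $o(1)$, and these events have a bounded range of dependence.

Consider a cubical shell of thickness $\ell$ and radius at most $N$. By counting paths, such blocks cross its middle third with probability at most $e^{-c\log^2N}$. If they do not, enlarge the inner cube by the attached clusters and their neighbouring blocks. Its boundary edges then lie in the shell and have good endpoints. We call this a *good boundary*.

We claim that, except with probability $\exp(-N^{0.99})$, the region $N/3\le|w|\le2N/3$ contains $N^{1-o(1)}$ disjoint good boundaries whose sites are all screened. Goodness follows from the independence of separated shells.

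For screening, let $R=2^ir^2$ with $i\ge0$. Call $w$ *$R$-bad* if the Green functions of $\Lambda(w,R)$ and $\Lambda(w,2R)$ differ by more than $e^{-cR}$ on $\Lambda(w,R/2)$. This has probability at most $e^{-cR}$, by (2.6). A site that is $R$-bad for no $R$ is screened.

Divide the radii into intervals of length $R$. Each contains the radius of an $R$-bad site with probability at most $e^{-cR}$, again with a bounded range of dependence. Except with probability $\exp(-cN^{0.995})$, fewer than $N^{0.995}/R$ intervals do so, for every $R$. Most shells avoid all of these intervals, which proves the claim.

**(iv) Improvement of $\lambda$.** Let $s_1,m_1,r_1$ be the scales at which (C.1) is to be proved, and fix an admissible pair $x,x'$ at these scales. Use steps (ii) and (iii) with $N=m_1$ and $s=(4d/\lambda)\log N$. Except with probability $e^{-9s_1}$, the following hold:

- the claim of step (iii);
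- the bounds (3.1)–(3.3) with error $s_1\log s_1$, throughout $B(0,2r_1)$;
- $\sum_{|w|\le N}\chi_w\le s_1N^{o(1)}$.

For the last statement, split the sum into $O(r^{2d})$ sums of independent terms, and use $\mathbb E\chi_w\le N^{-4d}$.

From now on we condition on $\mathcal F_{\Lambda(0,N)}$. W.h.p. the exceptional event has conditional probability at most $e^{-8s_1}$. By (2.6), we may work with $T$ in place of $T^*$ at the large scale. We may also assume that $\{T(x,x')\le2r_1-2s_1\}$ has probability at most $2e^{-\lambda's_1}$, since otherwise we are done. Let $\mathcal E$ be the complement of these two events. Put

$$Z=T(x,0)+T(0,x')+5\log(s_1+|G(0,0)|),\qquad\Phi(t)=\mathbb P(Z\le t).$$

W.h.p. $\Phi(t_0)\ge1/2$, where $t_0=2r_1+r_1^{6/7}$. Suppose that $t\le t_0$ and $\Phi(t)\ge10e^{-\lambda's_1}$. Put

$$D_w=\Big(T(0,w)+\min_{w'\sim w}T(w',x')-T(0,x')\Big)_+.$$

On $\mathcal E$, formula (2.5) gives $\sum e^{-D_w}\ge N^{1-o(1)}$, the sum being over good screened sites with $N/3\le|w|\le2N/3$. Terms with $D_w>d\log N$ contribute $O(1)$. So there is $0\le k\le d\log N$ such that

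$$\sum_w\mathbb P(\mathcal A_w)\ge N^{1-o(1)}e^k\Phi(t),$$

where $\mathcal A_w=\mathcal E\cap\{Z\le t,\ D_w\le k+1,\ w\text{ good and screened}\}$.

Apply (C.3) with $a=0$ and $a'=x'$. The modification lowers $T(0,x')$ by at least $s-k-o(s)$. By (2.4), it changes $G(0,0)$ by $O(e^{-cN})$.

It also raises $T(x,0)$ by at most 1. Otherwise (2.4) would give $v\in B(w,r)$ with $T(x,v)\le T(x,0)-cN$. The triangle inequality through $v$ and $w'$ would then give $T(x,x')\le2r_1-2s_1$, which is excluded on $\mathcal E$.

Thus $Z\le t-\Delta$ on $\mathcal A_w^+$, where $\Delta=s-k-o(s)\in[s/2,s]$. Summing (C.3) over $w$, we obtain

$$s_1N^{o(1)}\Phi(t-\Delta)+CN^de^{-8s_1}\ge N^{1-o(1)}e^{k-\lambda s}\Phi(t).$$

Since $s_1=N^{16/17}$ and $e^{(1-\lambda)k}\ge N^{-1/100}$, it follows that

$$\Phi(t-\Delta)\ge N^{1/25}e^{-\lambda\Delta}\Phi(t)\ge e^{-\lambda''\Delta}\Phi(t),\qquad\lambda''=\lambda\Big(1-\frac1{100d}\Big)<\lambda'.$$

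Iteration from $t_0$ gives $\Phi(2r_1-s_1-1)\ge e^{-\lambda''s_1-o(s_1)}$, and the assumed lower bound on $\Phi(t)$ holds at every step. Finally, resample the origin. By (C.2), the new $T(x,x')$ is at most $Z$ with probability at least $1/2$. This proves (C.1) for $\lambda'$.

## Appendix D. Verification of (6.6)

The density of $\mathbb Q=\mathbb Q_t$ with respect to $\mathbb P$ is a product of factors attached to the disjoint cubes $\Lambda(w,\log^2L)$, $w\in\mathcal Z$. Each factor is bounded in $L^{1+\delta}(\mathbb P)$. Let $S$ be a union of at most three cubes of side at most $\sqrt b$. By Hölder's inequality,

$$\mathbb P(\mathcal B|\mathcal F_S)\le\vartheta\quad\Longrightarrow\quad\mathbb Q(\mathcal B)\le C\vartheta^{\delta/2}.\tag{D.1}$$

Let $\mathcal E$ be the event that, in $\Lambda(0,L^2)$, the triangle inequality holds with error $C_1\log L$ and

$$c|x-x'|-C_1\log L\le T(x,x')\le C_1(1+|x-x'|)\log L.$$

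For large $C_1$ we have $\mathbb Q(\mathcal E^c)\le L^{-2d-3}$. The upper bounds follow from (3.1), (3.2) and (D.1). For the lower bound, (2.1), (2.6) and (D.1) give $|G|\le L^C$ on $\Lambda(0,4L^2)$, and $|G|\le e^{-c\log^2L}$ at distance about $\log^2L$. One then iterates (2.5).

We may assume $\epsilon<1$. Use appendix C with $s=A'\log L$ and $\lambda=\epsilon/(2A')$, where $A'$ is large compared with $A+C_1$. Put $\ell=r^2\log^2L$.

By step (iii) of appendix C, (2.6) and (D.1), w.h.p. every $w_0\in\mathsf A$ is surrounded by two good screened boundaries, at distances in $[\ell,2\ell]$ and $[3\ell,4\ell]$. One of them stays at distance at least $\ell/3$ from $\mathcal Z$. Suppose that $\mathcal E$ holds and $|\Pi_{w_0}|\ge L^{-A}$. Apply (2.5) to $G(0,w_0)$ on that boundary, and use the triangle inequality. This gives an edge $\{w,w'\}$ with

$$T(0,w)+T(w',y)\le T+(A+C)\log L.$$

Each $w$ arises from at most $C\ell^d$ sites $w_0$. For such $w$, the conditional law in $B(w,r)$ under $\mathbb Q$ is the original one, so (C.3) applies. The modified potential $V''$ has $T''\le T-s/2$. By (2.4), it also has $T''\ge T-(\log L)^C$.

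Call $w$ *pivotal* for $V''$ if $|w|,|w-y|\ge cL$, and some $V\in\mathcal E$ agrees with $V''$ outside $B(w,r)$ and has $T\ge T''+s/2$. We have shown that the left-hand side of (6.6) is at most

$$L^{\epsilon/2+o(1)}\,\mathbb E_{\mathbb Q}\big[\#\{\text{pivotal sites}\};\ |T-u|\le2b\big]+O(L^{-3}).$$

It remains to show that any $V''\in\mathcal E$ has at most $L^{1+o(1)}$ pivotal sites. Let $w$ be pivotal, and write $\lesssim$ for an inequality up to an additive $(\log L)^C$. By (2.4),

$$T(x,x')\ge T''(x,x')+1\quad\Longrightarrow\quad T''(x,w)+T''(w,x')\lesssim T''(x,x').\tag{D.2}$$

For the pair $0,y$, this shows that $k=\lfloor T''(0,w)\rfloor$ lies strictly between $T''(0,0)$ and $T''(0,y)$. Apply (2.5) to $\{x\in\Lambda(0,L^2):T''(0,x)\le k\}$. We obtain a site $x_k$, depending only on $V''$ and $k$, with

$$|T''(0,x_k)-k|\le C\log L,\qquad T''(0,x_k)+T''(x_k,y)\le T''(0,y)+C\log L.$$

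By the triangle inequality for $V$, the hypothesis of (D.2) holds for the pair $0,x_k$ or for the pair $x_k,y$. In the first case, $T''(w,x_k)\lesssim0$. In the second case the same is true, since

$$T''(x_k,y)\lesssim T''(0,y)-k\lesssim T''(w,y).$$

Hence $|w-x_k|\le(\log L)^C$. There are $O(L\log L)$ values of $k$, and (6.6) follows.
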